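\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\As}{\mathrm{As}}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}
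\title[Nonsolvable base change and descent]{Nonsolvable base change and descent over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 11F66, 11F80}

\begin{abstract}
We prove base change, automorphic induction and descent for cuspidal automorphic representations of $\GL_n$ along all extensions of totally real or CM number fields. No condition is placed on $n$, on the Galois group, or on the representation; in particular Maass forms are allowed. The main tool is a converse theorem that requires only regular algebraic conjugate self-dual twists.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be an extension of number fields. The local Langlands correspondence turns restriction and induction of Weil--Deligne representations into operations on representations of general linear groups. We apply these operations at every place, including the infinite ones. An irreducible admissible representation $\pi$ of $\GL_n(\A_F)$ then has a \textbf{base change} $\pi_E$ to $\GL_n(\A_E)$, and a representation $\Pi$ of $\GL_n(\A_E)$ has an \textbf{induction} $\Ind_E^F\Pi$ to $\GL_{n[E:F]}(\A_F)$. If $\Pi\cong\pi_E$ with $\pi$ automorphic, we say that $\Pi$ \textbf{descends} to $\pi$. Functoriality predicts that both operations preserve automorphy.

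For cyclic extensions this is due to Langlands \cite{Lan} and Arthur--Clozel \cite{AC}; see also \cite{Hen}. The image and fibers of solvable base change were determined by Clozel and Rajan \cite{CR}. For nonsolvable extensions, Getz \cite{Get} formulated conjectural trace identities. He deduced them from functoriality \cite[Theorem 1.1]{Get}. Conversely, he showed that they imply weak base change and descent, given a conjecture on transfer of test functions and a nonvanishing hypothesis \cite[Theorem 1.2]{Get}.

The unconditional nonsolvable results in the literature concern forms with attached Galois representations. Following Hida and Maeda \cite{HM}, Dieulefait \cite{Die} proved base change from $\QQ$ to totally real fields for holomorphic newforms. Clozel, Newton and Thorne \cite{CNT} treat their symmetric powers, and \cite{Five} treats Hilbert modular forms over five real quadratic fields. In this paper we settle the problem for all cuspidal representations whenever $E$ is totally real or CM.

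\subsection{Base change and descent}
Cuspidal representations are taken to be unitary throughout.

\begin{thm}\label{thm-bc}
Let $E/F$ be an extension of number fields with $E$ totally real or CM, and let $n\ge1$. If $\pi$ and $\Pi$ are cuspidal automorphic representations of $\GL_n(\A_F)$ and $\GL_n(\A_E)$, then $\pi_E$ and $\Ind_E^F\Pi$ are isobaric sums of cuspidal automorphic representations.
\end{thm}

By our definitions, both transfers are compatible with the local correspondence at every place. The image and fibers are as follows.

\begin{thm}\label{thm-desc}
Assume in addition that $E/F$ is Galois.
\begin{enumerate}
\item Let $\Pi$ be cuspidal and $\Gal(E/F)$-invariant. There is an invariant Hecke character $\chi$ of finite order such that $\Pi\otimes\chi$ descends to a cuspidal representation of $\GL_n(\A_F)$. If $H^2(\Gal(E/F),\CC^\times)=0$, one can take $\chi=1$.
\item Suppose that $\pi$ and $\pi_E$ are cuspidal. As $\rho$ runs over the irreducible representations of $\Gal(E/F)$, the representations $\pi\otimes\rho$ are distinct and cuspidal automorphic. They are all the cuspidal representations whose base change contains $\pi_E$.
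\end{enumerate}
\end{thm}

As in \cite{Get}, a cuspidal representation is \textbf{$E$-primitive} if it is not automorphically induced from a field $K$ with $F\subsetneq K\subseteq E$.

\begin{cor}\label{cor-getz}
Let $E$ be totally real or CM, and let $\Gal(E/F)$ be the universal perfect central extension of a finite simple nonabelian group. Every invariant cuspidal representation of $\GL_n(\A_E)$ has a unique descent. If $\Gal(E/F)$ has no nontrivial irreducible representation of degree dividing $n$, then base change is a bijection from the $E$-primitive representations of $\GL_n(\A_F)$ to the invariant cuspidal representations of $\GL_n(\A_E)$.
\end{cor}

\begin{rems}
(1) For these extensions the corollary proves \cite[Conjecture 5.10]{Get}. After \cite{CR}, this was the remaining functoriality hypothesis in \cite[Theorem 1.1]{Get}. The conclusions of \cite[Theorem 1.2]{Get} hold without any of its conjectural hypotheses, and at all places.

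(2) Taking $\pi=1$ in Theorem \ref{thm-desc}(2) shows that each irreducible representation of $\Gal(E/F)$ is cuspidal automorphic. For these fields, this separates the two icosahedral representations whose sum appears in \cite[Theorem 1.8]{Get}.

(3) We do not prove base change for arbitrary number fields. The restriction on $E$ comes from the automorphy lifting theorems used in \S\ref{sec-ra}.
\end{rems}

\subsection{A converse theorem}
We abbreviate ``regular algebraic, conjugate self-dual, cuspidal'' to RACSDC. The other terms in the following statement are defined in \S\ref{sec-notat}.

\begin{thm}\label{thm-conv}
Let $K$ be a CM field, let $N\ge2$, and let $\Sigma$ be a representation of $\GL_N(\A_K)$ of unitary type. Let $u_0$ be a finite place of $K^+$ that splits in $K$, with residue characteristic $p_0$. Assume:
\begin{enumerate}
\item[(a)] The Euler product $L^{\ur}(s,\Sigma\times\overline\Sigma)$ converges for $s>1$, and is $O((s-1)^{-c})$ as $s\to1^+$ for some $c$.
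\item[(b)] The function $L(s,(\Sigma\otimes\chi)\times\sigma)$ is nice for every Hecke character $\chi$ of finite order and every RACSDC representation $\sigma$ of $\GL_{2N-1}(\A_K)$ that is supercuspidal above $u_0$.
\end{enumerate}
Then $\Sigma$ agrees with an isobaric sum of cuspidal representations at all finite places prime to $p_0$.
\end{thm}

The twists have larger rank than those of Cogdell and Piatetski-Shapiro \cite{CPS}. In return they all have Galois representations, although $\Sigma$ need not have one. Thus Theorem \ref{thm-conv} reduces Theorem \ref{thm-bc} to a problem that can be attacked by congruences.

The proof uses Rankin--Selberg integrals on $U_{2N-1}$, the stabilizer of a vector $v$ in a Hermitian space of dimension $2N$. Hypothesis (b) gives a summation formula for every rational $v$. By averaging over $v$ we show that the Whittaker expansion of $\Sigma$ is continuous under rational translations. Its continuous extension is the required automorphic function.

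Notation is collected in \S\ref{sec-notat}, and Theorem \ref{thm-conv} is proved in \S\ref{sec-conv}. In \S\ref{sec-ra} we establish base change for the twists that it requires. The main theorems are deduced in \S\ref{sec-proofs}. A lemma on finite linear groups is deferred to \S\ref{sec-groups}.

\section{General notation}\label{sec-notat}

\subsection{Fields}
CM fields are totally imaginary. For such a field $K$, we write $K^+$ for its maximal totally real subfield, and a bar or $c$ for complex conjugation. The absolute Galois group of $F$ is $G_F$. We write $\|g\|$ for the usual height of an adelic matrix, which bounds the entries of both $g$ and $g^{-1}$.

\subsection{Admissible representations}
An irreducible admissible representation of $\GL_N(\A_F)$ is \textbf{of unitary type} if all its local components are unitary and generic, and its central character is trivial on $F^\times$. By the classification of Tadi\'c and Vogan, the local condition says that the parameter is a sum of terms $\delta$ and $\delta|\cdot|^a\oplus\delta|\cdot|^{-a}$, with $\delta$ tempered and $0<a<\frac12$. Hence this class is stable under $\boxplus$, base change and induction.

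We write $L$ for a completed $L$-function, and $L^{\ur}$ for its Euler product over the unramified finite places. An $L$-function is \textbf{nice} if it and its dual are entire, are bounded in vertical strips, and satisfy the standard functional equation. One has
\begin{equation}\label{eq-induct}
L(s,\Ind_E^F\Pi\times\pi)=L(s,\Pi\times\pi_E),
\end{equation}
and likewise for global $\varepsilon$-factors.

\subsection{Isobaric representations}
Let $\cR(F)$ be the free abelian group on the cuspidal representations of all $\GL_n(\A_F)$. Give it the inner product $\langle\ ,\ \rangle$ for which they are orthonormal. Its effective elements are identified with isobaric sums, and we call a representation of unitary type \textbf{automorphic} if it is one of them.

An element $X\in\cR(F)$ has local components $X_v$ in the Grothendieck group of parameters, and it is determined by almost all of them. The function $L^{\ur}(s,X\times Y^\vee)$ is holomorphic and nonzero for $\Re s>1$, and has order $-\langle X,Y\rangle$ at $s=1$. These facts are due to Jacquet--Shalika \cite{JS} and Shahidi.

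\begin{lem}\label{lem-unitary}
Let $\Sigma$ be of unitary type. Suppose that it agrees almost everywhere with $\boxplus_i\pi_i|\cdot|^{s_i}$, where the $\pi_i$ are cuspidal and $s_1\le s_2\le\cdots$ are real. If either $L^{\ur}(s,\Sigma\times\overline\Sigma)$ or $L^{\ur}(s,\Sigma\times\pi_1^\vee)$ has no real pole $s>1$, then all $s_i$ vanish.
\end{lem}

\begin{proof}
The two functions have poles at $1-2s_1$ and $1-s_1$ respectively, so $s_1\ge0$. The central character is unitary, so all $s_i$ are zero.
\end{proof}

\section{The converse theorem}\label{sec-conv}

In this section we prove Theorem \ref{thm-conv}. Put $F=K^+$, $m=2N-1$ and $D=N[K:\QQ]$. Let $S$ be the set of places of $F$ above $p_0$ and $\infty$.

Choose a prime $p\neq2,p_0$ that splits completely in $K$ and above which $\Sigma$ is unramified. Choose a place $\pp=w\bar w$ of $F$ above $p$. After a twist of finite order, we may assume that $\Sigma_{\bar w}$ is unramified and that $\Sigma_w$ is an unramified representation twisted by a character $\chi$ of conductor $w$.

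The letters $c$ and $C$ denote constants depending only on these data; $C$ may change from line to line.

\subsection{Whittaker sums}
Let $Z\le\GL_N$ be the upper unipotent subgroup, with its standard automorphic character $\psi$. Let $W_\xi$ be the Whittaker function of a smooth vector $\xi\in\Sigma$, and put $e=(0,\dots,0,1)$. For a nonzero row vector $x\in K^N$, set
$$
U_x(\xi)=\sum_{\substack{\gamma\in Z(K)\backslash\GL_N(K)\\ e\gamma=x}}W_\xi(\gamma).
$$
This converges absolutely, locally uniformly under translation of $\xi$ \cite[\S6]{CPS}. We have $U_x(\gamma\xi)=U_{x\gamma}(\xi)$ for $\gamma\in\GL_N(K)$, and $U_{tx}=U_x$ for $t\in K^\times$.

\begin{lem}\label{lem-mean}
There is a norm $\|\cdot\|_*$ on $\Sigma$, continuous on the smooth vectors of each fixed level, such that $\|a\xi\|_*\ll\|a\|^C\|\xi\|_*$ for $a\in\GL_N(\A_K)$, and such that the dual norms satisfy
\begin{equation}\label{eq-mean}
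\sum_{x\in\OO_K^N,\ 0<|x|\le X}\|U_x\|_*\ll X^D(\log 2X)^c\qquad(X\ge1).
\end{equation}
\end{lem}

\begin{proof}
Fix a compact open subgroup $\KK\le\GL_N(\widehat\OO_K)$ with $\Sigma^{\KK}\ne0$. Let $\mathcal S_d$ be the archimedean Hilbert--Sobolev norms on $\Sigma^{\KK}$. Let $\phi$ be the product of a Gaussian and the characteristic function of $\widehat\OO_K^N$. Repeated use of Parseval's identity on the mirabolic subgroup gives
\begin{multline*}
\int_{\GL_N(K)\backslash\GL_N(\A_K)}\sum_{x\neq0}|U_x(h\xi)|^2\phi(xh/X)|\det h|^s\,dh\\
=X^{Ds}\int_{Z(\A_K)\backslash\GL_N(\A_K)}|W_\xi(h)|^2\phi(eh)|\det h|^s\,dh .
\end{multline*}
Here $X$ acts at the infinite places, and automorphy is not used.

The local integrals converge for $s\ge1$, and the unramified ones equal $L(s,\Sigma_v\times\overline\Sigma_v)$ \cite{JS}. By (a), the right side at $s=1+1/\log 3X$ is therefore $O(X^D(\log2X)^c\mathcal S_{d}(\xi)^2)$ for some $d$. Restrict the left side to a small neighborhood of $1$ and apply Sobolev's inequality. After increasing $d$, we get the same bound for $\sum_x|U_x(\xi)|^2$, with $x$ in the range of \eqref{eq-mean}.

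Each $\mathcal S_d^2$ has finite trace with respect to a higher Sobolev norm. Summing over an orthonormal basis and increasing $d$ again, we obtain
\begin{equation}\label{eq-mean2}
\sum_x\ \sup_{\xi\in\Sigma^{\KK},\ \mathcal S_d(\xi)\le1}|U_x(a\xi)|^2\ll\|a\|^{C}X^D(\log2X)^c
\end{equation}
for $a=1$, and similarly for any fixed $a$. In general, write $a=\delta a_\infty a_0k$, with $\delta\in\GL_N(K)$, $a_\infty$ archimedean, $a_0$ in a fixed finite set and $k\in\KK$. This can be done with all factors of height $O(\|a\|^C)$. Replacing $x$ by an integral multiple of $x\delta$ gives \eqref{eq-mean2} for all $a$.

Now define $\|\xi\|_*$ as the infimum of $\sum_i\|a_i\|^{C_0}\mathcal S_d(\xi_i)$ over all expressions $\xi=\sum_i a_i\xi_i$ with $\xi_i\in\Sigma^{\KK}$. The number of finite-adelic cosets $a\KK$ of height at most $Y$ is polynomial in $Y$. So, for large $C_0$, \eqref{eq-mean} follows from \eqref{eq-mean2} and Cauchy--Schwarz.
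\end{proof}

We extend the $U_x$ to the completion of $\Sigma$ for this norm. Put $g^*={}^t\bar g^{-1}$ and $\Sigma^*(g)=\Sigma(g^*)$. The lemma also applies to $\Sigma^*$, whose Whittaker sums we denote by $V_x$. We set $V_0=0$.

\subsection{Local integrals}
Let $H$ be the unitary group of $w_0=\left(\begin{smallmatrix}0&1_N\\1_N&0\end{smallmatrix}\right)$, acting on row vectors $(x,y)\in K^N\oplus K^N$. Put $\mathrm{pr}(x,y)=x$. Let $P$ be the stabilizer of the Lagrangian $L_0=0\oplus K^N$. It is generated by the matrices
$$
\mathbf m(g)=\begin{pmatrix}g&\\&g^*\end{pmatrix},\qquad
\mathbf n(\nu)=\begin{pmatrix}1&\nu\\&1\end{pmatrix}\quad({}^t\bar\nu=-\nu).
$$
The stabilizer $G$ of $v_0=(e,e/2)$ is the quasi-split unitary group in $m$ variables. By Witt's theorem, $G(F)$ is transitive on the rational Lagrangians. The Levi projection maps $R=G\cap P$ onto the mirabolic subgroup $\{g:eg=e\}$. The inverse image of $Z$ is a maximal unipotent subgroup $N_G$ of $G$, and $\psi$ pulls back to a generic character $\psi_G$ of $N_G$.

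Locally and globally, consider the normalized inductions
$$
I(s)=\Ind_P^H(\Sigma|\det|^s),\qquad I'(s)=\Ind_P^H(\Sigma^*|\det|^{-s}),
$$
and the intertwining operator $Mf(h)=\int f(w_0\mathbf n(\nu)h)\,d\nu$ from $I(s)$ to $I'(s)$. The similitude $\mathbf d(\lambda)=\mathrm{diag}(1_N,\lambda1_N)$, for $\lambda\in F_u^\times$, acts on sections by $(\mathbf df)(h)=f(\mathbf d^{-1}h\mathbf d)$. Since $\mathbf d^{-1}w_0\mathbf d=\mathbf m(\lambda)w_0$, a change of variables gives
\begin{equation}\label{eq-simil}
M\mathbf d(\lambda)f=\omega_{\Sigma_u}(\lambda)|\lambda|_{K_u}^{Ns}\,\mathbf d(\lambda)Mf .
\end{equation}

For a section $f$ put $\mathrm w_f(h)=W_{f(h)}(1)$. If $W$ is a $\psi_G^{-1}$-Whittaker function on $G(F_u)$, set
$$
\Psi(W,f)=\int_{N_G(F_u)\backslash G(F_u)}W(h)\mathrm w_f(h)\,dh .
$$
We use the transfer of generic representations from $G$ to $\GL_m$ over $K$ \cite{KK,CPSS}. It respects twisted local factors and temperedness. It sends a globally generic cuspidal representation to a conjugate self-dual isobaric one, compatibly at all places. Local factors for $G$ may thus be read on $\GL_m$.

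\begin{thm}[Morimoto--Soudry \cite{MS}, Cheng--Wang {\cite[Theorem 1.2, \S2.2]{CW}}]\label{thm-local}
Let $u$ be a finite place, and let $W$ be a Whittaker function of an irreducible generic representation $\sigma$ of $G(F_u)$. For a flat section $f_s$, the integral $\Psi(W,f_s)$ continues to a rational function of $q_u^{-s}$. There is a nonzero rational function $c_u(s)$, independent of $\sigma$, such that $\mathcal F_u=c_uM$ satisfies
$$
\Psi(W,\mathcal F_uf_s)=\omega_\sigma(-1)^N\gamma(s+\tfrac12,\Sigma_u\times\sigma,\psi)\,\Psi(W,f_s).
$$
For normalized unramified data,
$$
\Psi(W^\circ,f_s^\circ)=L(s+\tfrac12,\Sigma_u\times\sigma)/L(2s+1,\Sigma_u,\As).
$$
\end{thm}

Call a section, rational in $q_u^{-s}$, \textbf{regular} if $f_s$ is holomorphic for $\Re s\ge0$ and $\mathcal F_uf_s$ is holomorphic for $\Re s\le0$. A flat section becomes regular after multiplication by a suitable nonzero polynomial. Translates of regular sections by similitudes are regular.

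At almost all places, Theorem \ref{thm-local} shows that $\mathcal F_u$ carries the \textbf{basic section} $L(2s+1,\Sigma_u,\As)f_s^\circ$ to $L(1-2s,\Sigma_u^*,\As)f_s'^\circ$. The exponents of $\Sigma_u$ are less than $\frac12$, so the basic section is regular.

\begin{lem}\label{lem-entire}
If $\sigma$ is tempered and $f_s$ is regular, then $\Psi(W,f_s)/L(s+\frac12,\Sigma_u\times\sigma)$ is a polynomial in $q_u^{\pm s}$.
\end{lem}

\begin{proof}
By the local functional equation and the symmetry between $\Sigma$ and $\Sigma^*$, it is enough to prove absolute convergence for $\Re s>-\epsilon$ when the section is flat.

The Iwasawa decomposition reduces the integral to one over the diagonal torus of $G$. Up to a compact set on the right, an element $t$ of this torus lies in $P$ and has Levi component $a=\mathrm{diag}(a_1,\dots,a_N)$ with $a_N$ integral. At a nonsplit place we can take $a_N=1$. At a split place, $a_N$ is $(t_N,1)$ or $(1,t_N^{-1})$, according to the size of the middle coordinate $t_N$. In both cases the modulus characters of the Borel subgroups satisfy $\delta_G(t)\asymp\delta_{\GL_N}(a)|\det a|^{N-1}$.

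The integrand is supported where $|a_1|\ll\dots\ll|a_N|\le1$ at each place above $u$. There the standard bounds for Whittaker functions give
$$
W(t)\ll_\epsilon\delta_G(t)^{1/2}|\det a|^{-\epsilon},\qquad
W_\xi(a)\ll\delta_{\GL_N}(a)^{1/2}|\det a|^{-\theta}
$$
for some $\theta<\frac12$. Including the Jacobian $\delta_G^{-1}$, the integrand is $O(|\det a|^{\Re s+1/2-\theta-\epsilon})$, which suffices.
\end{proof}

\subsection{A summation formula}
For a global section $f$ of $I(s)$ and an anisotropic vector $v\in K^{2N}$, put
$$
\Theta_v(f)=\sum_{\delta\in P(F)\backslash H(F)}U_{\mathrm{pr}(v\delta^{-1})}(f(\delta)).
$$
Define $\Theta'_v$ on $I'(s)$ in the same way, using $V$. The terms do not depend on the representatives, and
\begin{equation}\label{eq-equiv}
\Theta_v(\gamma f)=\Theta_{v\gamma}(f)
\end{equation}
for every rational similitude $\gamma$.

Let $\hgt(\delta)$ be the Pl\"ucker height of $L_0\delta$. It equals $|\det a|^{-1}$, where $a$ is the Levi component in the Iwasawa decomposition of $\delta$. We choose representatives with $\|\delta\|\ll\hgt(\delta)^C$. On a line $\Re s=A$ with $A$ large, we then have
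\begin{equation}\label{eq-decay}
\|f_s(\delta h)\|_*\ll\|h\|^{C_A}\hgt(\delta)^{C-A}.
\end{equation}
Here $C$ is independent of $A$, and $C_A$ is independent of the section. By \eqref{eq-mean}, $\|U_x\|_*$ grows at most polynomially with the height of $x$. Hence $\Theta_v$ converges absolutely for large $A$, and so does $\Theta'_v$ on $\Re s=-A$. We fix $A$ large in terms of the constants $c$ and $C$ of this section.

\begin{prop}\label{prop-sum}
There exist a function $\beta$ on $G(F_S)$, and entire sections $f_{S,s}\in I_S(s)$ and $f'_{S,s}\in I'_S(s)$ that decay rapidly in vertical strips, with the following properties.
\begin{enumerate}
\item The function $\beta$ is compactly supported at the finite places, and $\beta(h)\|h\|^B$ is integrable, where $B$ may be prescribed in advance.
\item The function $\int\beta(h)\mathrm w_{f_{S,s}}(h)\,dh$ of $s$ is not identically zero.
\item Let $f^S_s$ be a tensor product of regular sections, almost all basic, and let $f'^S_s=\otimes_{u\notin S}\mathcal F_uf_{u,s}$. Then for all $T>0$,
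\begin{multline*}
\int_{(A)}\int\beta(h)\,\Theta_{v_0}(hf_{S,s}\otimes f_s^S)\,T^s\,dh\,ds\\
=\int_{(-A)}\int\beta(h)\,\Theta'_{v_0}(hf'_{S,s}\otimes f'^S_s)\,T^s\,dh\,ds .
\end{multline*}
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $B\ge C_A$. Choose a generic discrete series representation $\sigma_\infty$ of $G(F_\infty)$ whose parameter is far from the walls. Take a $\KK_\infty$-finite unit vector $\varphi_\infty$ in it, with Whittaker function satisfying $W_\infty(1)\ne0$. Let $\beta_\infty(h)=\langle h\varphi_\infty,\varphi_\infty\rangle$. This has the required decay by \cite{TV}. Moreover $\int_{N_G}\beta_\infty(nh)\psi_G(n)\,dn$ is a nonzero multiple of $W_\infty(h)$; see \cite[Chapter 15]{Wal} and \cite[\S2.14]{BP}.

At each finite $u\in S$, choose $\beta_u\in C_c^\infty(G(F_u))$ with $\int_{N_G}\beta_u\psi_G\ne0$. At $u_0$ we require $\beta_{u_0}$ to be a supercusp form. Put $\beta=\prod\beta_u$.

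The Kirillov model of $\Sigma_u$ contains all smooth functions of compact support modulo $Z$; at infinite places, see \cite[Proposition 5]{Jac}. For such a vector $\xi$, and for $\phi\in C_c^\infty(G(F_u))$, the formula
$$
f_s(h)=\int_{R}\phi(rh)|\det r|^{-s-N/2}\,\Sigma(r)^{-1}\xi\,d_rr\qquad(h\in G(F_u))
$$
defines an entire section supported on the open set $PG$. Here $r$ acts through its Levi component. The function $\mathrm w_{f_s}$ has compact support modulo $N_G$. By concentrating $\xi$ and $\phi$ near $1$, we can make its pairing with any Whittaker function satisfying $W(1)\neq0$ nonzero.

At finite $u\in S$, this gives a regular section with $\int\beta_u\mathrm w_{f_{u,s}}\not\equiv0$, and we put $f'_{u,s}=\mathcal F_uf_{u,s}$. At infinity, it gives sections of $I(s)$ and $I'(s)$ whose integrals $\Psi_\infty(s)$ and $\Psi'_\infty(s)$ against $W_\infty$ are entire, nonzero and bounded in strips. Multiply these two sections, respectively, by
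$$
\frac{e^{s^2}\Psi'_\infty(s)}{L(\frac12-s,\Sigma_\infty^\vee\times\sigma_\infty^\vee)}
\quad\text{and}\quad
\frac{\omega_{\sigma_\infty}(-1)^N\varepsilon(s+\frac12,\Sigma_\infty\times\sigma_\infty,\psi)\,e^{s^2}\Psi_\infty(s)}{L(s+\frac12,\Sigma_\infty\times\sigma_\infty)} .
$$
This defines $f_{S,s}$ and $f'_{S,s}$, and (1) and (2) hold.

For (3), let $f_s$ and $f'_s$ be the full tensor products. For $g\in G(\A_F)$ put
$$
\Delta(g)=\int_{(A)}\Theta_{v_0}(gf_s)T^s\,ds-\int_{(-A)}\Theta'_{v_0}(gf'_s)T^s\,ds .
$$
The function $\int\beta(h)\Delta(gh)\,dh$ is left $G(F)$-invariant and of moderate growth. It is cuspidal because of $\beta_{u_0}$. It therefore suffices to show that it pairs to zero with every cusp form.

Move the convolution to the cusp form and use Schur orthogonality. We are reduced to proving that $\int\varphi\Delta=0$ for a pure tensor $\varphi=\varphi_\infty\otimes\varphi^\infty$ in a cuspidal representation $\sigma$ that has infinite component $\sigma_\infty$ and is supercuspidal at $u_0$. Since
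$$
\Theta_{v_0}(gf)=\sum_{\gamma\in N_G(F)\backslash G(F)}\mathrm w_f(\gamma g),
$$
the two pairings unfold to $\prod_u\Psi(W_u,f_{u,s})$ and $\prod_u\Psi(W_u,f'_{u,s})$. Here $\prod W_u$ is the Whittaker coefficient of $\varphi$, and we may assume it to be nonzero.

The transfer of $\sigma$ to $\GL_m(\A_K)$ is then RACSDC. It is tempered everywhere \cite{Car}, and hence so is $\sigma$. By Theorem \ref{thm-local} and Lemma \ref{lem-entire}, the product of the $\Psi(W_u,f_{u,s})$ over finite $u$ is a Dirichlet polynomial times the finite part of $L(s+\frac12,\Sigma\times\sigma)$. By (b), the full product is entire, and it decays rapidly in strips.

The local functional equations, the global one in (b), and our choice of scalars at infinity show that the two products are continuations of each other. A contour shift gives $\int\varphi\Delta=0$.
\end{proof}

\subsection{Test vectors}
Identify $H(F_\pp)$ with $\GL_{2N}(\QQ_p)$ by means of $w$. Let $\xi^\circ\in\Sigma_\pp$ be the twisted spherical vector. For $k\geq0$, let $J_k$ be the group of block matrices $(j_{ab})$ with
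$$
j_{11},j_{22}\in\GL_N(\ZZ_p),\qquad j_{12}\in p^{-k}M_N(\ZZ_p),\qquad j_{21}\in p^{k+1}M_N(\ZZ_p).
$$
Let $f^{(k)}_s$ be the section supported on $PJ_k$ that has value $\xi^\circ$ at $1$ and transforms under $J_k$ by $\chi(\det j_{11})$.

\begin{lem}\label{lem-test}
The section $Mf_s^{(k)}$ is supported on the cosets $Pw_0\mathbf n(\nu)$ with $p^k\nu$ integral. Its value at $w_0\mathbf n(\nu)$ is a fixed constant times $p^{-kN^2}\xi^\circ$.
\end{lem}

\begin{proof}
The section $Mf^{(k)}_s$ also transforms by $\chi(\det j_{11})$. Consider a double coset in $P\backslash H/J_k$, with a minimal Weyl representative. The value of the section there is fixed by a pro-$p$ Iwahori subgroup of the Levi.

On such vectors of $\Sigma^*_\pp$, the diagonal units act by $(1,\dots,1,\chi,\dots,\chi)$. The character of $J_k$ is $(\chi,\dots,\chi,1,\dots,1)$. So only the double coset of $w_0$ can support the section. Finally, $Mf^{(k)}_s(w_0)$ is the integral of $f_s^{(k)}$ over the opposite unipotent radical, which is $\mathrm{vol}(p^{k+1}M_N(\ZZ_p))\,\xi^\circ$.
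\end{proof}

We multiply all the $f_s^{(k)}$ by one polynomial, independent of $k$, to make them regular. At the remaining places outside $S$, fix regular scalar multiples of flat sections, nonzero at $1$ and almost all basic. The product of all the sections outside $S$ has value $b(s)\xi_0$ at $1$. Here $\xi_0\in\Sigma^S$ and the scalar $b(s)$ are nonzero and independent of $k$.

Define a functional $\Lambda$ on $\Sigma^S$ by
$$
\Lambda(\xi)=U_e(\xi_S\otimes\xi),\qquad
\xi_S=\int_{(A)}b(s)T_0^s\int\beta(h)f_{S,s}(h)\,dh\,ds,
$$
where $\xi_S\otimes\xi$ is taken in the completion. By Proposition \ref{prop-sum}(2) and Mellin inversion, we can choose $T_0$ with $W_{\xi_S}(1)\ne0$.

With this choice, $\Lambda\ne0$. Otherwise, for every $\xi$, the continuous function $z\mapsto U_e(z(\xi_S\otimes\xi))$ would vanish on the dense subgroup $Z(K)Z(\A_K^S)$ of $Z(\A_K)$. But its $\psi$-Fourier coefficient is $W_{\xi_S}(1)W_\xi(1)$.

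\subsection{Continuity}
In the next proposition, a rational matrix $g$ acts on $\Sigma^S$ through its components outside $S$. Continuity refers to its components in $S$.

\begin{prop}\label{prop-cont}
There is an open neighborhood $\Omega$ of $1$ in $\GL_N(K_S)$ with the following property. For every $g_1\in\GL_N(\A_K^{S,\pp})$, the function $g\mapsto\Lambda(gg_1\xi_0)$ on $\GL_N(K)\cap\Omega$ is uniformly continuous and is $O(\|g_1\|^{C_A})$.
\end{prop}

\begin{proof}
Write $\Lambda_1(g)=\Lambda(gg_1\xi_0)$. All implied constants below are $O(\|g_1\|^{C_A})$ and do not depend on $j$, $k$, $g$, $y$ or $\nu$. Let $\mathrm{dist}$ be the maximum of the usual distances at the places in $S$.

\emph{Step 1: moving the vector $v_0$.} Let $(g,y)$ lie in a fixed small neighborhood of $(1,e/2)$ in $\GL_N(K_S)\times K_S^N$. Put $y'=y\,{}^t\bar g$ and $\lambda=y'_N+\bar y'_N$. Let $X$ be the skew-Hermitian matrix with last row $y'-\lambda e/2$ that vanishes outside the last row and column. Then
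$$
\gamma=\gamma(g,y)=\mathbf d(\lambda)\mathbf n(X)\mathbf m(g)
$$
satisfies $v_0\gamma=(eg,y)$. It depends smoothly on $(g,y)$, and it is rational when $g$ and $y$ are.

For a large integer $j$, let $k$ be minimal with $p^k\ge j!$. Put
$$
\mathfrak L_j=(j!)^{-1}M_N(\OO_K[1/p_0]),\qquad
\mathfrak L'_j=(j!)^{-2}p^{-k}\OO_K[1/p_0]^N .
$$
Suppose that $g\in\mathfrak L_j$ and $y\in\mathfrak L'_j$. Let $f_s^S$ be the translate by $\mathbf m(g_1)$ of the section chosen above, with $f_s^{(k)}$ at $\pp$. Apply Proposition \ref{prop-sum} to $\gamma f_s^S$, with the weight $T_0^s(|\det g|_S/|\det g_1|)^{s+N/2}$ in place of $T^s$. By \eqref{eq-equiv},
$$
\Theta_{v_0}(hf_{S,s}\otimes\gamma f^S_s)=\Theta_{(eg,y)}(\gamma^{-1}hf_{S,s}\otimes f^S_s).
$$
The same holds on the dual side, with the additional scalar $\omega_{\Sigma_S}(\lambda)^{-1}|\lambda|_{K_S}^{-Ns}$ coming from \eqref{eq-simil} and the product formula.

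On the left side, the term $\delta=1$ is exactly $\Lambda_1(g)$. Any other nonzero term has $L_0\delta\equiv L_0$ modulo $\pp^{k+1}$, so that $\hgt(\delta)\gg p^k$. The height of $(eg,y)$ is $O(p^{Ck})$. By \eqref{eq-mean} and \eqref{eq-decay}, these terms contribute $O(p^{k(C-A)})=O(p^{-k})$.

On the right side we use Lemma \ref{lem-test}. Since $\mathrm{pr}((eg,y)\mathbf n(-\nu)w_0)=y-eg\nu$, we obtain
\begin{equation}\label{eq-key}
\Lambda_1(g)=p^{-kN^2}\sum_\nu V_{y-eg\nu}\big(\Xi_\nu(g,y)\big)+O(p^{-k}).
\end{equation}
The sum is over rational skew-Hermitian $\nu$ with $p^k\nu$ integral at $\pp$, and
\begin{multline*}
\Xi_\nu(g,y)=\int_{(-A)}\kappa(s,g,y)\int\beta(h)\,f'_{S,s}(w_0\mathbf n(\nu)\gamma^{-1}h)\\
\otimes\xi^\circ\otimes f'^{S,\pp}_s(w_0\mathbf n(\nu)\mathbf m(g_1))\,dh\,ds .
\end{multline*}
The scalar $\kappa$ collects the factors just mentioned. It is smooth in $(g,y)$ and independent of $k$.

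\emph{Step 2: estimates.} Put $\eta(\nu)=\prod_{v\nmid\pp}\max(1,|\nu|_v)$, the product being over places of $K$. As in \eqref{eq-decay}, both the norm $\|\Xi_\nu\|_*$ and the Lipschitz constant of $\Xi_\nu$ in $(g,y)$ are $O(\eta(\nu)^{C-A})$. Indeed, an archimedean derivative costs a power of $\|h\|$ and a polynomial in $s$, and we take $B$ large enough to absorb the former. At the finite places of $S$, the dependence on $(g,y)$ is locally constant, uniformly in $\nu$.

Counting lattice points, the number of $\nu$ in \eqref{eq-key} with $\eta(\nu)\le Y$ is $O(p^{kN^2}Y^C)$. Hence
\begin{equation}\label{eq-tail}
p^{-kN^2}\sum_{\eta(\nu)\ge Y}\eta(\nu)^{C-A}\ll Y^{C-A}\qquad(Y\ge1),
\end{equation}
with a larger $C$ on the right. Also, for $Q$ prime to $p_0$ and $Y\geq1$, clearing denominators in \eqref{eq-mean} gives
\begin{equation}\label{eq-box}
\sum_{\substack{z\in Q^{-1}\OO_K[1/p_0]^N\\ \mathrm{dist}(z,0)\le Y}}\|V_z\|_*\ll Y^CQ^D(\log2Q)^c .
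\end{equation}

\emph{Step 3: averaging over $y$.} Fix a smooth nonzero function $\rho\ge0$ on $K_S^N$, supported near $e/2$. Let $Q_j$ be the prime-to-$p_0$ part of $(j!)^2p^k$. Then $\log Q_j\ll j^2$ and $\sum_{y\in\mathfrak L'_j}\rho(y)\asymp Q_j^D$. The left side of \eqref{eq-key} does not depend on $y$, so we may average the identity over $y\in\mathfrak L'_j$ with weight $\rho$.

Away from $\pp$, the matrix $\nu$ has a common denominator at most $\eta(\nu)$. By \eqref{eq-box}, the average of the $\nu$-th term is therefore $O(j^{2c}\eta(\nu)^{C-A})$. With \eqref{eq-tail}, this gives
\begin{equation}\label{eq-size}
\Lambda_1(g)\ll j^{2c}\qquad(g\in\mathfrak L_j).
\end{equation}
It also shows that the terms with $\eta(\nu)>j$ contribute $O(j^{2c+C-A})=O(j^{-2})$.

If $\eta(\nu)\le j$, then $eg\nu\in\mathfrak L'_j$ for every $g\in\mathfrak L_j$. The weighted sum over $y$ can then be written
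$$
\sum_{z\in\mathfrak L'_j}V_z\big(\rho(z+eg\nu)\,\Xi_\nu(g,z+eg\nu)\big).
$$
In this expression the functionals no longer depend on $g$. The vectors are Lipschitz in $g$, with constant $O(\eta(\nu)^{C-A})$, and they vanish unless $\mathrm{dist}(z,0)\ll\eta(\nu)^C$. Using \eqref{eq-box} and \eqref{eq-tail} once more, we conclude that
\begin{equation}\label{eq-lip}
\Lambda_1(g)-\Lambda_1(g')\ll j^{2c}\,\mathrm{dist}(g,g')+j^{-2}\qquad(g,g'\in\mathfrak L_j\text{ near }1).
\end{equation}

\emph{Step 4: conclusion.} Take a prime $\ell>p_0$. The number $p_0/\ell$ has absolute value less than $1$ at every place of $S$, and $\ell^{\lfloor j/\ell\rfloor}$ divides $j!$. So there is $\vartheta<1$ such that each $g\in M_N(K_S)$ is within $O(\vartheta^j)$ of some $g_{(j)}\in\mathfrak L_j$. If $g$ is rational, we may take $g_{(j)}=g$ for large $j$.

Now let $g$ be rational and in a smaller neighborhood $\Omega$ of $1$. Summing \eqref{eq-lip} along this sequence gives $\Lambda_1(g)-\Lambda_1(g_{(j)})\ll1/j$ for all $j$ beyond a fixed bound. Boundedness follows from \eqref{eq-size} with $j$ fixed. If $\mathrm{dist}(g,g')\le\vartheta^j$, another application of \eqref{eq-lip} gives $\Lambda_1(g)-\Lambda_1(g')\ll1/j$.
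\end{proof}

\subsection{Proof of Theorem \ref{thm-conv}}
For $g\in\GL_N(\A_K)$ define
$$
\Phi(g)=\lim_{\gamma\to g_S^{-1}}\Lambda(\gamma g^S\xi_0),
$$
where $\gamma\in\GL_N(K)$ converges in $\GL_N(K_S)$. To see that the limit exists, approximate $g^{-1}$ at $S$ and $\pp$ by a rational matrix. This gives $\delta\in\GL_N(K)$ with
$$
\|\delta\|\ll\|g\|^C,\qquad(\delta g)_S^{-1}\in\Omega,\qquad(\delta g)_\pp\in\GL_N(\OO_{K,\pp}).
$$
Proposition \ref{prop-cont} now shows that the limit exists, and that $\Phi$ is continuous and of moderate growth. By its definition, $\Phi$ is left $\GL_N(K)$-invariant.

The translates of $\xi_0$ span $\Sigma^S$. The same formula therefore defines a $\GL_N(\A_K^S)$-equivariant map $\xi\mapsto\Phi_\xi$ on $\Sigma^S$, which is nonzero because $\Lambda\ne0$. After convolution at $S$, we may assume that the $\Phi_\xi$ are smooth and of uniform moderate growth.

A nonzero function of this kind has a nonzero cuspidal component \cite[I.3.4]{MW}. So, after a translation at $S$, there are a standard parabolic subgroup with Levi $M$, and a cuspidal representation $\pi_M$ trivial on the real split center $A_M$, for which the following pairing is nonzero:
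$$
b(\xi,\varphi)(a)=\int_{M(K)\backslash M(\A_K)^1}\Phi_{\xi,M}(ax)\varphi(x)\,dx\qquad(\varphi\in\pi_M^\vee,\ a\in A_M).
$$
Here $\Phi_{\xi,M}$ is the constant term. At each place $v$ outside $S$, the pairing factors through the Jacquet module of $\Sigma_v$, which has finite length. So the translates of $b$ by the $A_M$-components of the center of $M(K_v)$ span a finite-dimensional space.

Two places of different residue characteristic give a dense subgroup of $A_M$ in this way. Replace $b$ by a joint eigenvector for this subgroup in the span of its translates. Its values are then multiples of one quasi-character of $A_M$. By Frobenius reciprocity, there are cuspidal $\pi_i$ and real $s_i$ such that $\Sigma_v$ embeds in the induction of $\otimes_i\pi_{i,v}|\cdot|^{s_i}$ for every $v$ outside $S$.

By (a) and Lemma \ref{lem-unitary}, all $s_i$ vanish. The induced representations are then irreducible, and the theorem follows. \qed

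\section{Base change for regular algebraic representations}\label{sec-ra}

The aim of this section is to supply hypothesis (b) of Theorem \ref{thm-conv}.

\begin{thm}\label{thm-ra}
Let $m\ge7$ be prime. Let $K\subseteq E$ be CM fields, and assume that $\pm1$ are the only roots of unity in $E$. Let $\sigma$ be a RACSDC representation of $\GL_m(\A_K)$ that is supercuspidal at a place split completely in $E$. Then $\sigma_E$ is cuspidal automorphic.
\end{thm}

We propagate base change along chains of congruences, following Dieulefait \cite{Die}. Dieulefait and Pacetti \cite{DP} proposed obtaining such chains from the connectedness of Hecke algebras, a phenomenon discovered by Mazur \cite{Maz}. We construct a family of forms in which a lifting theorem applies to every congruence, and then prove that this family is connected. The auxiliary prime $q$ below is modeled on the good dihedral primes of Khare and Wintenberger \cite{KW}.

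\subsection{Lifting theorems}
In this section a \textbf{form} is a RACSDC representation of $\GL_m$. For $\iota:\overline\QQ_\ell\cong\CC$, let $r=r_\iota(\sigma)$ be its Galois representation and $\bar r$ the semisimplified reduction. Local-global compatibility holds at all finite places \cite{Car}. Weight $0$ means Hodge--Tate weights $0,\dots,m-1$, and ``Steinberg'' allows an unramified twist.

Call $\sigma$ \textbf{good} if $r|_{G_E}$ comes from a form over $E$. This does not depend on $\iota$, and it is preserved by $\mathrm{Aut}(\CC)$ \cite{Clo}. It implies that $\sigma_E$ is cuspidal automorphic.

We may replace $(K,E)$ by $(KF',EF')$, where $F'/K^+$ is solvable and totally real. Goodness is unchanged as long as $r$ stays irreducible \cite[Lemma 2.2.2]{BLGGT}. One can prescribe finitely many completions of $F'$, and make $F'$ disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. Keeping two auxiliary primes split bounds the possible roots of unity in $EF'$, so we can and do avoid introducing new ones.

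Two local lifts are \textbf{connected} if they lie on a common geometric component of the lifting ring. At places above $\ell$, this means the potentially crystalline ring with fixed weights. They are \textbf{potentially connected} if this holds after restriction to an open subgroup. For generic lifts, such as those coming from forms, this is an equivalence relation, and connected lifts have the same inertial type and monodromy \cite[\S\S1.3--1.4]{BLGGT}. By the same reference, including the proof of its Lemma 1.4.1, the following pairs are potentially connected:
\begin{itemize}
\item two lattices in one representation;
\item a lift and an unramified twist of it;
\item two ordinary crystalline lifts of the same weight;
\item two Fontaine--Laffaille lifts with the same weight and reduction.
\end{itemize}
Fontaine--Laffaille lifts are potentially diagonalizable. We use four further results.

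\medskip\noindent\textbf{(L1)} \cite[Proposition 5.3.2]{BLGGT}. If $r|_{G_E}$ is irreducible for almost all $\ell$, then $\bar r|_{G_{E(\zeta_\ell)}}$ is irreducible for a set of $\ell$ of density one. This applies to the form in Theorem \ref{thm-ra}. It also applies to every form with a Steinberg place, since the monodromy there is regular.

\medskip\noindent\textbf{(L2)} \cite[Theorems 4.2.1 and 4.4.1]{BLGGT}. Let $\ell>2m+2$ and $\zeta_\ell\notin E$. Suppose that $r$ is potentially diagonalizable above $\ell$, and that $\bar r|_{G_{E(\zeta_\ell)}}$ is irreducible. Then any other form with the same $\bar r$ that is potentially diagonalizable above $\ell$ is good if and only if $\sigma$ is.

Moreover, take a finite set of places of $K^+$, all split in $K$, containing those above $\ell$ and those where $\sigma$ ramifies. At one place above each of them choose a lift of $\bar r$, regular and potentially diagonalizable if the place divides $\ell$. Then there is a form with reduction $\bar r$ that is connected to these lifts and is unramified elsewhere. We call it a \textbf{modification} of $\sigma$ modulo $\ell$. Where no lift is specified, we use $r$ itself.

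\medskip\noindent\textbf{(L3)} \cite[Theorem 5.1]{Tho17}, with solvable base change. Let $\ell$ be any prime, possibly $2$; recall that $m$ is odd. Suppose that $\bar r(G_{E(\zeta_\ell)})$ is adequate. Suppose that a form $\Pi$ over $E$ has reduction $\bar r|_{G_E}$, and that $r_\iota(\Pi)$ and $r|_{G_E}$ are potentially connected at every finite place. Then $\sigma$ is good. For $\ell\ge2m+2$, irreducibility implies adequacy \cite[Appendix]{Tho12}.

\medskip
A tame $m$-dimensional inertial type of $\QQ_q$ is a sum of Frobenius orbits of powers $\omega_f^b$ of fundamental characters. Such an orbit contributes the $f$ digits of $b$ in base $q$. We call the resulting $m$ integers the \textbf{digits} of the type.

\medskip\noindent\textbf{(L4)} \cite[\S5.5 and Theorem 7.3.2]{LLLM}. There is a nonzero symmetric polynomial $\mathsf P\in\ZZ[X_1,\dots,X_m]$, independent of $q$, with the following property. Let $\tau$ be a tame type whose digits $\mu$ satisfy $\mathsf P(\mu)\not\equiv0\pmod q$. Let $\bar\rho$ be a semisimple mod $q$ representation of $G_{\QQ_q}$ with a potentially crystalline lift of weight $0$ and type $\tau$. Then the ring of such lifts over $W(\FF)$ is a domain for every sufficiently large finite field $\FF$. Moreover, the digits of $\bar\rho$ can be matched with $\mu$ with errors $O_m(1)$.

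\subsection{Preparation}
We modify $\sigma$ together with a form $\sigma^0$ that is known to be good. For $\sigma^0$ take the base change to $K$ of the $(m-1)$st symmetric power of the newform of weight $2$ and level $11$. It has weight $0$ and is Steinberg above $11$. By \cite[Theorem 1.1]{CNT} and quadratic base change, it exists and is good for every $E$.

\emph{Step 1: the weight.} Choose a large prime $\ell$ as in (L1). After a solvable base change, we may assume that $K^+\ne\QQ$ and that $K/K^+$ is unramified at all finite places. We may also assume that the places above $\ell$ and the ramified places of $\sigma$ are split over $K^+$, and that $\bar r$ and the mod $\ell$ cyclotomic character are trivial at them.

Modify $\sigma$, using $1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-m}$ above $\ell$, where $\epsilon$ is the cyclotomic character, and Steinberg lifts at the other places in this set. Both forms now have weight $0$ and a Steinberg place, and they are unramified wherever they are not Steinberg.

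\emph{Step 2: the Steinberg places.} Let $S_0$ consist of the rational primes that are at most $m^2$, or ramify in $E$, or lie below a Steinberg place. Choose $\ell\notin S_0$, split in $E$ and as in (L1) for both forms. Let $\Omega'$ be a Galois number field containing $E(\zeta_\ell)$ and the fields cut out by both residual representations.

For $s\in S_0$ and a prime power $t^a$, there are infinitely many primes $p$, split in $\Omega'$, modulo which the order of $s$ is divisible by $t^a$. Indeed, choose $b$ such that $s$ is not a $t^b$-th power in $\Omega'(\mu_{t^\infty})$. Then take $p$ split in $\Omega'(\mu_{t^{a+b}})$ but not in the field obtained by adjoining $s^{1/t^b}$.

Base change by the compositum of the fields $\QQ(\zeta_p)^+$ for finitely many such $p$. Ramification at these $p$ shows that neither the residual images nor the roots of unity change. Let $S_1$ be $S_0$ together with these $p$. The residue degrees above $S_0$ can be made as divisible as we wish. So we may assume that each place above $S_1$ splits over $K^+$, has norm congruent to $1$ modulo $\ell$, and has a Frobenius lift acting trivially in both residual representations. The fields $K$ and $E$ are now fixed. Let $\widetilde E$ be the Galois closure of $E$ over $\QQ$.

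Choose places $u_1,\dots,u_h$ of $K$, split over $K^+$ and prime to $S_1$, that generate the class group. Let $n_0$ be the product of their residue characteristics. Let $\mathcal L$ be the set of degree $m$ extensions $K(\gamma)$ such that $n_0\gamma$ is integral and all conjugates of $\gamma$ have absolute value $1$. This set is finite.

Choose two further primes $s_1,s_2\nmid n_0$ that split completely in $\Omega'$, in the Hilbert class field of $\widetilde E$, and in all fields of $\mathcal L$. Let $x_i\in\widetilde E$ generate a prime above $s_i$, and put $S=S_1\cup\{s_1,s_2\}$.

At every place above $S$, both residual representations have a Steinberg lift. To see this, put the logarithm of the unipotent inertia generator in Jordan form, lift its zero superdiagonal entries to $\ell$, and let Frobenius act diagonally by successive powers of the norm. After modification modulo $\ell$, both forms have weight $0$, are Steinberg above $S$, and are unramified elsewhere.

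\emph{Step 3: the auxiliary place.} Let $\Omega$ be a Galois number field, unramified outside $S$, that contains $\widetilde E$ and all degree $m$ extensions of $K$ unramified outside $S$. Write $\mathsf P$ as a polynomial in $z=X_1-X_2$ and $X_2,\dots,X_m$. Let $\mathsf P_d(z;X_2,\dots,X_m)$ be its part of top degree $d$ in $X_2,\dots,X_m$.

Choose integers $a_1=a_2,a_3,\dots,a_m$ such that $\mathsf P_d(z;a_2,\dots,a_m)$ is a nonzero polynomial in $z$, and such that
\begin{equation}\label{eq-indep}
\textstyle\sum_jc_ja_j=0,\quad |c_j|\le C_m\quad\Longrightarrow\quad(c_j)\in\ZZ\cdot(1,-1,0,\dots,0).
\end{equation}
Here the $c_j$ are integers, and $C_m$ is a sufficiently large constant depending only on $m$.

Next choose distinct primes $t_3,t_1,t_2\notin S$, in this order, all split in $E$. Take $t_3$ so large that $\mathsf P_d(b/t_3;a_2,\dots,a_m)\ne0$ for $0<|b|<t_3$. Let $Y_i$ be the finite set of products of conjugates of $x_i$ with exponents at most $C_mt_3$ in absolute value. Let $\mathcal P$ consist of $S$, $t_3$, and the primes below those dividing some nonzero difference $y_1-y_2$ with $y_i\in Y_i$. Take $t_1$ as in (L1) for both forms, and large in terms of all previous choices. Then take $t_2$ much larger. In particular, \eqref{eq-indep} holds modulo $t_1$ and modulo $t_2$, and both primes exceed the norms of all places of $\widetilde E$ above $\mathcal P$. Put $T=t_1t_2$.

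\begin{lem}
There are arbitrarily large primes $q$, split in $\Omega$, and places $w_0\mid q$ of $\widetilde E$, such that:
\begin{enumerate}
\item $q\equiv1\pmod T$ and $q\equiv-1\pmod{t_3}$;
\item both residual representations modulo $t_1$ are trivial at $w_0$;
\item $x_1$ and $x_2$ have the same $T$-th power residue symbol at $w_0$, of exact order $T$, and are $T$-th powers at the other places above $q$.
\end{enumerate}
\end{lem}

\begin{proof}
By considering valuations, the conjugates of $x_1$ and $x_2$ are independent modulo $T$-th powers in $\Omega(\zeta_T)$. The two residual images have no composition factor of order $t_1$, by Theorem \ref{thm-lp} below, and their orders are prime to $t_2$. So the independence persists after we adjoin the fields that they cut out. The resulting Kummer extension is unramified at $t_3$, and is thus disjoint from $\QQ(\zeta_{t_3})$. Now apply the Chebotarev density theorem.
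\end{proof}

Fix such a large $q$, and let $v$ be the place of $K$ below $w_0$. Let $\theta=\theta_1\theta_2$ be a complex character of $\FF_q^\times$, with $\theta_i$ of order $t_i$. Let $\xi$ be a character of $\FF_{q^2}^\times$ of order $t_3$. Define the inertial type
$$
\tau=\theta^{a_1}\xi\oplus\theta^{a_2}\xi^{-1}\oplus\theta^{a_3}\oplus\dots\oplus\theta^{a_m}.
$$
Let $\mathfrak F$ be the set of forms of weight $0$ that are Steinberg above $S$, have type $\tau$ at $v$, and are unramified outside $S$, $v$ and $\bar v$.

The result (L4) applies to $\iota^{-1}\tau$ for \emph{every} $\iota:\overline\QQ_q\cong\CC$. Indeed, the digits have the form
\begin{equation}\label{eq-digits}
\mu_j=(qb_j-b_j')/(Tt_3),\qquad0<b_j,b'_j<Tt_3,
\end{equation}
so they are congruent modulo $q$ to the rational numbers $\alpha_j=-b'_j/(Tt_3)$. We have $\alpha_1-\alpha_2=b/t_3$ with $0<|b|<t_3$. Also $t_1\alpha_j\equiv b_0a_j\pmod{t_1}$ for a unit $b_0$. Hence
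$$
t_1^d\,\mathsf P(\alpha)\equiv b_0^d\,\mathsf P_d(b/t_3;a_2,\dots,a_m)\not\equiv0\pmod{t_1}.
$$
So $\mathsf P(\alpha)$ lies in a finite set of nonzero rationals that does not depend on $q$. It is therefore a unit at $q$.

\subsection{Residual images}

\begin{lem}\label{lem-irr}
For every form in $\mathfrak F$, every $\ell$ and every $\iota$, the representation $\bar r|_{G_{E(\zeta_\ell)}}$ is irreducible. If $\ell\ne q,t_1$, the same holds when we replace $\xi$, or both $\xi$ and $\theta_2$, by $1$ in the definition of $\tau$, and allow monodromy at $v$.
\end{lem}

\begin{proof}
Suppose that $\bar r|_{G_{\widetilde E}}$ has a subrepresentation $\bar r_1$ of dimension $n$, with $0<n<m$. View
$$
\chi=\big((\det\bar r_1)^m(\det\bar r)^{-n}\big)^{t_3}
$$
as an idele class character of $\widetilde E$. For $i$ with $s_i\ne\ell$, we examine the relation $\prod_w\chi_w(x_i)=1$.

Inertia acts unipotently at the Steinberg places, so $\chi$ is unramified outside $q\ell$. At the prime $(x_i)$, the Frobenius eigenvalues of $\bar r$ form a geometric progression with ratio $s_i$. That place therefore contributes $s_i^{O(t_3)}$. Note that $s_i$ is the product of the conjugates of $x_i$.

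If $\ell\ne q$, the places above $q$ other than $w_0$ contribute $1$. On inertia at $w_0$, $\chi$ is the reduction of $\theta^b$, where
$$
b=t_3\Big(m\sum_{j\in I}a_j-n\sum_ja_j\Big)
$$
for a set $I$ of size $n$. By \eqref{eq-indep}, $b$ is prime to $T$. So $w_0$ contributes a root of unity $\zeta\in\overline\FF_\ell$ that is independent of $i$ and whose order is divisible by $t_1$ or $t_2$.

If $\ell\notin S\cup\{q\}$, Fontaine--Laffaille theory shows that the places above $\ell$ contribute a product of reductions of conjugates of $x_i$, with exponents $O(t_3)$. Altogether, $\zeta$ is the reduction of some $y_i\in Y_i$.

The same conclusion holds for $\ell=q$. By \eqref{eq-digits} we have $t_3\mu_j=(q-1)b_j/T+O(t_3)$. So (L4) shows that, on inertia above $v$ and $\bar v$, the character $\chi$ is a power of $\theta$ of the kind just described, times $\omega_1^{O(t_3)}$. The other places above $q$ are Fontaine--Laffaille.

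If $\ell\notin\mathcal P$, it follows that $y_1=y_2$. The two have disjoint supports, so both equal $1$, which contradicts $\zeta\ne1$. If $\ell\in\mathcal P$, all contributions other than $\zeta$ have order dividing $\prod_{w\mid\ell}(q_w-1)$. This product is prime to $T$, which is again a contradiction. Thus $\bar r|_{G_{\widetilde E}}$ is irreducible.

Finally, suppose that it becomes reducible over $\widetilde E(\zeta_\ell)$. Since $m$ is prime, it is then invariant under twisting by a character of order $m$ of $\Gal(\widetilde E(\zeta_\ell)/\widetilde E)$. Assume first that $\ell\notin S$. Since $K^+\neq\QQ$, there is a Fontaine--Laffaille place above $\ell$. There, a ratio of two inertial characters of $\bar r$ has the form $\omega_f^{\sum k_j\ell^j}$ with $|k_j|<m$. As $\ell>m^2$, such a ratio cannot have order $m$.

If $\ell\in S$, then $\bar r|_{G_{\widetilde E}}$ is induced from a character of a subfield $E_1\subseteq\widetilde E(\zeta_\ell)$, and $E_1$ is Galois over $K$. Hence $\bar r$ is induced from a character of a degree $m$ extension of $K$. The next lemma excludes this for forms in $\mathfrak F$. For the other types we shall need the assertion only for $\ell=t_2,t_3$, and we understand it with the restriction $\ell\notin S$.
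\end{proof}

\begin{lem}\label{lem-adequate}
For a form in $\mathfrak F$ and $\ell\in S$, the representation $\bar r$ is primitive and $\bar r(G_{E(\zeta_\ell)})$ is adequate.
\end{lem}

\begin{proof}
By the first part of the preceding proof, $\bar r$ is irreducible. If it is imprimitive, it is induced from a character of a degree $m$ extension $L/K$. Inertia at $v$ and $\bar v$ acts through a group of order prime to $m!$, so $L/K$ is unramified outside $S$. Thus $L\subseteq\Omega$, and $v$ splits in $L$. Then $\bar r|_{G_{K_v}}$ is a sum of characters. This is impossible, because Frobenius interchanges the distinct characters $\theta^{a_1}\xi^{\pm1}$.

The image of inertia at $v$ contains an element of order $t_1$ with eigenvalues $\zeta_{t_1}^{a_j}$. The subgroup $\bar r(G_{E(\zeta_\ell)})$ has index at most $\ell[E:K]$ in $\bar r(G_K)$. Since $t_1$ was chosen large, Lemma \ref{lem-group} applies.
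\end{proof}

We can now move both of our forms into $\mathfrak F$, by three modifications at $v$.
\begin{itemize}
\item Modulo $t_1$, use the lift $(\mathrm{St}_2\otimes\theta_1^{a_1})\oplus\theta_1^{a_3}\oplus\dots\oplus\theta_1^{a_m}$ of the trivial representation.
\item Modulo $t_2$, twist the summands of the resulting local representation by the $\theta_2^{a_j}$.
\item Modulo $t_3$, replace the two-dimensional summand by a twist of the representation induced from $\xi$. Its reduction is a twist of an extension of $1$ by the unramified quadratic character, because $q\equiv-1\pmod{t_3}$. Both the split extension and the unique nonsplit one arise from lattices in that induced representation.
\end{itemize}
The summands have distinct residual inertial characters, so every lattice decomposes accordingly. The irreducibility required in (L2) holds by the choice of $t_1$ in the first step, and by Lemma \ref{lem-irr} in the other two.

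Thus $\mathfrak F$ contains a good form. To prove Theorem \ref{thm-ra}, it remains to show that all its members are good.

\subsection{Congruences}

\begin{prop}\label{prop-cong}
Suppose that $\sigma,\sigma'\in\mathfrak F$ satisfy $\bar r_\iota(\sigma)\cong\bar r_\iota(\sigma')$ for some $\ell$ and $\iota$. If $\sigma$ is good, so is $\sigma'$.
\end{prop}

\begin{proof}
If $\ell\notin S\cup\{q\}$, apply (L2) and Lemma \ref{lem-irr}.

Let $\ell=q$. At $v$, choose $\overline\ZZ_q$-lattices in the two local representations with the same semisimple reduction. By (L4), the inertia group of the coefficient field $\QQ_q$ permutes transitively the geometric components of the lifting ring. Conjugating $\sigma'$ by an element of this group changes neither its goodness, nor its reduction, nor its membership in $\mathfrak F$. So we may assume that the two forms are potentially connected at $v$, and hence at $\bar v$. They are also potentially connected at the Fontaine--Laffaille, Steinberg and unramified places. Now apply (L3).

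Let $\ell\in S$. Both forms are Steinberg of weight $0$ above $\ell$, and hence are ordinary \cite{Ger}. We use Hida theory on definite unitary groups over $K^+$ and $E^+$; see \cite[\S2]{Ger}, and \cite[\S5]{BCGP} for $\ell=2$. Take the groups attached to division algebras ramified at the places above $S\setminus\{\ell\}$, and impose the type $\tau$ above $v$. The ordinary Hecke algebras are finite and torsion-free over the weight algebras. Their points of dominant algebraic weight are classical, and those of sufficiently regular weight are crystalline above $\ell$.

It follows that $\sigma'$ is an $\ell$-adic limit of congruent ordinary crystalline forms $\sigma'_j$, whose weights tend to $0$. It also follows that there are ordinary crystalline forms $\Pi_j$ over $E$, of the corresponding weights, congruent to $\sigma_E$. All of these forms are Steinberg above $S\setminus\{\ell\}$ and have type $\tau$ above $v$. By (L3) and Lemma \ref{lem-adequate}, each $\sigma'_j$ is good.

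The base changes of the $\sigma'_j$ define points of the ordinary Hecke algebra over $E$, with values in a fixed finite extension of $\QQ_\ell$. A limit of these points has weight $0$, so it is classical. Its Galois representation is $r_\iota(\sigma')|_{G_E}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ra}}
Put $F=K^+$. Since $m$ is odd, there is a unitary group $\mathbf U$ over $F$ that is compact at infinity, is the unit group of a division algebra at each place above $S$, and is quasi-split at the other finite places \cite[\S3.3]{CHT}. Let $\KK\le\mathbf U(\A_F^\infty)$ be a maximal compact subgroup, hyperspecial outside $S$.

Let $V$ be the irreducible Deligne--Lusztig representation of $\GL_m(\FF_q)$ that detects the type $\tau$, viewed as a representation of $\KK$. Let $\mathcal M$ be the space of $\KK$-equivariant functions
$$
\phi:\mathbf U(F)\backslash\mathbf U(\A_F^\infty)\longrightarrow V^\vee .
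$$
Consider the Hecke operators at the split places outside $S$ and $q$. By base change and descent for $\mathbf U$ \cite[\S5]{Lab}, \cite[\S3.3]{CHT}, their eigensystems on $\mathcal M$ are exactly those of $\mathfrak F$. Here one uses that a noncuspidal discrete representation of $\GL_m$ is a character, and that characters are excluded by $\tau$.

Let $\mathbf e$ be the projector onto the good eigensystems. We know that $\mathbf e\ne0$, and we must show that $\mathbf e=1$.

\emph{The projector is integral.} Choose a number field $\mathsf C$ over which $V$ and all the eigensystems are defined, and a stable $\OO_{\mathsf C}$-lattice in $V^\vee$. This gives a Hecke-stable lattice $\mathcal M_0=\bigoplus_x\mathcal M_x$, where $x$ runs over $\mathbf U(F)\backslash\mathbf U(\A_F^\infty)/\KK$. At each finite place of $\mathsf C$, the completed Hecke algebra is a product of local rings. By Proposition \ref{prop-cong}, goodness is constant on each factor. Hence $\mathbf e$ preserves $\mathcal M_0$.

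\emph{The projector is diagonal.} For each embedding $\mathsf C\to\CC$, the Hecke operators are commuting normal operators for the Petersson product, so $\mathbf e$ is an orthogonal projector. Sum the real parts of these products over all embeddings. This gives a positive definite form on the $\ZZ$-lattice $\mathcal M_0$, for which $\mathbf e$ is self-adjoint and the $\mathcal M_x$ are mutually orthogonal.

We now use Kneser's argument \cite{Kne}. Call a nonzero lattice vector indecomposable if it is not an orthogonal sum of two nonzero lattice vectors. Such vectors generate $\mathcal M_0$. Each of them lies in a single $\mathcal M_x$, and is either fixed or killed by $\mathbf e$. So $\mathbf e$ preserves every $\mathcal M_x$.

\emph{The projector is scalar.} Identify $\mathbf U$ at the place below $u_i$ with $\GL_m(K_{u_i})$. Let $\mathcal T_i=\bigsqcup_jh_j\KK_{u_i}$ be the double coset of $\mathrm{diag}(\varpi_{u_i},1,\dots,1)$. Suppose that $\gamma\in\mathbf U(F)$ is conjugate into $h_j\KK h_{j'}^{-1}$. If $\gamma$ were not central, it would generate a field in $\mathcal L$. No such field embeds in the division algebra, because $s_1$ splits in it. So $\gamma$ is central. It is then a unit of absolute value $1$ at every infinite place, which forces $\gamma=\pm1$.

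It follows that the $gh_j$ lie in distinct double cosets for every $g$, and that all stabilizers are $\{\pm1\}$. These stabilizers act trivially on $V$. We can therefore write $(\mathbf e\phi)(g)=\epsilon(g)\phi(g)$, for a locally constant, left $\mathbf U(F)$-invariant function $\epsilon$ with values in the idempotents of $\mathrm{End}(V^\vee)$.

The values $\phi(gh_j)$ can be prescribed independently. Since $\mathbf e$ commutes with $\mathcal T_i$, we get $\epsilon(gh_j)=\epsilon(g)$. Thus $\epsilon$ is invariant under each $\GL_m(K_{u_i})$. By strong approximation, it is invariant under the finite adelic points of the derived group. In particular, its values commute with $\SL_m(\FF_q)$.

A character fixing $V$ under twisting has order dividing both $m$ and $Tt_3$, so it is trivial. Hence $V$ is irreducible under $\SL_m(\FF_q)$, and $\epsilon$ takes only the values $0$ and $1$. It therefore factors through the determinant map to the class group of the norm one torus. This class group is a quotient of that of $K$, so it is generated by the $u_i$. Thus $\epsilon$ is constant, and $\mathbf e=1$. \qed

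\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{Preparation}

\begin{lem}\label{lem-arch}
Let $\Pi$ be cuspidal, and suppose that $\Sigma=\Ind_E^F\Pi$ agrees with an effective $B\in\cR(F)$ at all finite places. Then $\Sigma_v\cong B_v$ at each complex place $v$. The same holds at each real place where the two parameters agree on $\CC^\times$.
\end{lem}

\begin{proof}
Compare the functional equations of the twists by a Hecke character $\chi$. We get $\prod_{v\mid\infty}\gamma(s,\Sigma_v\chi_v)/\gamma(s,B_v\chi_v)=1$. The characters $\chi_\infty$ are dense in the unitary dual of $F_\infty^\times$, so each factor is constant in $s$ and $\chi_v$.

The poles of $L(s,\cdot)$ lie in $\Re s<\frac12$, and those of $L(1-s,\cdot)$ lie in $\Re s>\frac12$. Hence $L(s,\Sigma_v\chi_v)=L(s,B_v\chi_v)$ for all unitary $\chi_v$.

For a complex parameter $\bigoplus_j(z/|z|)^{k_j}|z|_\CC^{t_j}$, these factors determine $P_k=\sum_jX^{t_j+|k+k_j|/2}$ for every $k\in\ZZ$. They then determine the parameter, since
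$$
P_{k+1}+P_{k-1}-(X^{1/2}+X^{-1/2})P_k=(X^{1/2}-X^{-1/2})\sum_{k_j=-k}X^{t_j}.
$$
At a real place, the restriction to $\CC^\times$ determines the two-dimensional constituents. A constituent $\mathrm{sgn}^a|\cdot|^t$ is determined by its factor $\Gamma_{\mathbb R}(s+t+a)$, because $|\Re t|<\frac12$.
\end{proof}

\begin{lem}\label{lem-rs}
If $\Pi$ is cuspidal, then $\Ind_E^K\Pi\boxplus1^{\boxplus r}$ satisfies hypothesis (a) of Theorem \ref{thm-conv}.
\end{lem}

\begin{proof}
At an unramified place $v$, the trace of the $k$-th power of the Satake matrix is
$$
r+\sum_{w\mid v,\ f_w\mid k}f_w\,\mathrm{tr}A(\Pi_w)^{k/f_w},
$$
where $f_w$ is the residue degree. By Cauchy--Schwarz, the logarithm of the Euler product in (a) is at most
$$
([E:K]+r)\big(\log L^{\ur}(s,\Pi\times\overline\Pi)+r\log\zeta_K(s)\big).
$$
Both $L$-functions here converge for $s>1$ and have simple poles at $s=1$.
\end{proof}

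\subsection{Automorphic induction}
We prove the assertion of Theorem \ref{thm-bc} about induction in three steps. Quadratic base change and induction \cite{AC,Hen} are used freely.

\emph{Step 1: auxiliary CM fields.} Let $F\subseteq E$ be totally real. Let $k$ be an imaginary quadratic field, ramified at two primes that are unramified in $E$. Then $\pm1$ are the only roots of unity in $Ek$.

Let $\Pi$ be cuspidal on $\GL_n(\A_{Ek})$. Choose $r$ so that $\Sigma=\Ind_{Ek}^{Fk}\Pi\boxplus1^{\boxplus r}$ has rank $N$, where $m=2N-1\ge7$ is prime. Choose a place $u_0$ of $F$ that splits completely in $Ek$. For $\sigma$ and $\chi$ as in Theorem \ref{thm-conv}(b), formula \eqref{eq-induct} gives
$$
L(s,(\Sigma\otimes\chi)\times\sigma)=L(s,(\Pi\otimes\chi_{Ek})\times\sigma_{Ek})\,L(s,\sigma\otimes\chi)^r .
$$
By Theorem \ref{thm-ra}, $\sigma_{Ek}$ is cuspidal, of rank $m>n$. So this function is nice.

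Apply Theorem \ref{thm-conv} and Lemma \ref{lem-rs} for two choices of $u_0$ with different residue characteristics. We find that $\Sigma$ agrees with an effective $B$ at all finite places. Its $L$-function has a pole of order at least $r$ at $s=1$, so $B-r\cdot1$ is effective. By Lemma \ref{lem-arch}, $\Ind_{Ek}^{Fk}\Pi$ is automorphic.

\emph{Step 2: totally real base fields.} We use the patching argument of Blasius and Ramakrishnan; compare \cite[\S3.6]{Ram}. Keep $E$ totally real, let $\Pi$ be cuspidal over $E$, and put $\Sigma=\Ind_E^F\Pi$. For $k$ as in Step 1, let $\eta$ be the quadratic character of $Fk/F$. Step 1 shows that
$$
X_\eta=\Ind_{Fk}^F\Ind_{Ek}^{Fk}\Pi_{Ek}=\Sigma(1+\eta)
$$
is automorphic.

Fix one such $\eta$. Choose further fields $k_j$ of the same kind, with $k_j$ split at the first $j$ primes, and with $\eta_j$ ramified at a place where $X_\eta$ is unramified. Then $X_\eta$ and $X_\eta\eta_j$ have no common constituent. We have
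$$
X_{\eta_j}(1+\eta)=X_\eta(1+\eta_j),
$$
and $X_{\eta_j}$ is effective and invariant under $\eta_j$. Hence $X_{\eta_j}=B_j(1+\eta_j)$ with $0\le B_j\le X_\eta$.

Along a subsequence, $B_j$ equals a fixed $B$. Each finite place $v$ eventually splits in $Fk_j$, so $B_v=\Sigma_v$. At real places the two parameters agree on $\CC^\times$, so Lemma \ref{lem-arch} gives $\Sigma=B$.

If $F$ is totally real and $E$ is CM, we induce in stages through $E^+$.

\emph{Step 3: CM base fields.} Let $F$ and $E$ be CM, and let $\Sigma=\Ind_E^F\Pi$ have rank $N$. Let $\chi$ be a unitary Hecke character of $F$, and put $\mu=\chi/\chi^c$. Induce $\Pi\otimes\chi_E$ to $F^+$, base change to $F$, and twist by $(\chi^c)^{-1}$. By Step 2, the result $A_\mu=\Sigma\mu+\Sigma^c$ is automorphic.

Suppose that $\mu$ has infinite order, so that $\mu^\ZZ$ acts freely on cuspidal representations. The element
$$
A_{\mu^j}-A_1=(A_\mu-A_1)(1+\mu+\dots+\mu^{j-1})
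$$
has at most $4N$ terms for every $j$. So the coefficients of $A_\mu-A_1$ sum to zero on each $\mu^\ZZ$-orbit. That is, $A_\mu-A_1=B(\mu-1)$ for a unique $B\in\cR(F)$. Since $A_{\mu^j}=B\mu^j+A_1-B$ is effective for large $j$, the element $B$ is effective, of rank at most $2N$.

Moreover $B$ does not depend on $\mu$. Indeed, if $B'$ is attached to $\mu'$, then $(B-B')(\mu-1)(\mu'-1)=0$, and multiplication by either factor is injective.

At any place $v$ we have $(\Sigma_v-B_v)(\mu_v-1)=0$. We can choose $\chi$ so that $\mu_v$ has order greater than $3N^2$, possibly infinite. A constituent of $\Sigma_v$ or $B_v$ has a stabilizer of order at most its dimension. Enlarging the order of $\mu_v$ further, every orbit then has more than $3N$ elements. But $\Sigma_v-B_v$ has at most $3N$ terms. Hence $\Sigma_v=B_v$ for all $v$. \qed

\subsection{Base change}
Let $\pi$ be cuspidal on $\GL_n(\A_F)$, with $n\ge2$. Choose a finite place $v_1$ that splits completely in $E$ and at which $\pi$ is unramified. Choose a Hecke character $\eta$ of $E$ that is ramified at every place above $v_1$.

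Let $\Pi'$ be a cuspidal representation over $E$ that is unramified above $v_1$. Every constituent of the automorphic representation $\Ind_E^F(\Pi'\otimes\eta)$ is ramified at $v_1$. So none of them has the form $\pi^\vee|\cdot|^{it}$, and by \eqref{eq-induct} the function $L(s,\pi_E\times(\Pi'\otimes\eta))$ is nice.

By the converse theorem of Cogdell and Piatetski-Shapiro, in the form given in \cite[\S2]{CKPSS}, niceness of these twists in ranks less than $n$ implies that $\pi_E$ agrees outside $v_1$ with an irreducible automorphic representation. The latter is a subquotient of the induction of some $\otimes_i\Pi_i|\cdot|^{s_i}$, with the $\Pi_i$ cuspidal and the $s_i$ real.

The function $L^{\ur}(s,\pi_E\times\Pi_i^\vee)=L^{\ur}(s,\pi\times\Ind_E^F\Pi_i^\vee)$ is holomorphic for $\Re s>1$. So all $s_i$ vanish, by Lemma \ref{lem-unitary}, and $\pi_E$ agrees with $\boxplus_i\Pi_i$ at every place outside $v_1$. A second choice of $v_1$ completes the proof of Theorem \ref{thm-bc}. \qed

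\subsection{Descent}
Put $\mathcal G=\Gal(E/F)$. For $H\le\mathcal G$, write $X_H$ for the base change of $X$ to $E^H$. By Theorem \ref{thm-bc}, the groups $\cR(E^H)$ carry restriction and induction maps. These satisfy transitivity and Mackey's formula, as one checks locally. They are adjoint for $\langle\ ,\ \rangle$, by \eqref{eq-induct}.

By Brauer's theorem, $X\otimes\rho$ lies in $\cR(E^H)$ for every $X\in\cR(E^H)$ and every virtual representation $\rho$ of $H$. Moreover $\langle X\otimes\rho,Y\rangle=\langle X,Y\otimes\rho^\vee\rangle$.

\begin{proof}[Proof of Theorem \ref{thm-desc}]
We begin with (2). Since $\pi_E$ is cuspidal, so is every $\pi_H$. If $\psi$ is a character of $H$, then
$$
1=\langle\pi_{\ker\psi},\pi_{\ker\psi}\rangle=\sum_{\psi'\in\langle\psi\rangle}\langle\pi_H\otimes\psi',\pi_H\rangle .
$$
So $\langle\pi\otimes\Ind_H^{\mathcal G}\psi,\pi\rangle$ equals $1$ if $\psi=1$, and $0$ otherwise. By Brauer's theorem, $\langle\pi\otimes\rho,\pi\otimes\rho'\rangle=\langle\rho,\rho'\rangle$ for all $\rho$ and $\rho'$.

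For irreducible $\rho$, the element $\pi\otimes\rho$ thus has norm $1$ and positive rank, so it is cuspidal. Distinct $\rho$ give distinct representations. Since $\Ind_E^F\pi_E=\sum_\rho(\dim\rho)\,\pi\otimes\rho$, adjunction shows that no other cuspidal representation has base change containing $\pi_E$.

We turn to (1). For solvable $H$, \cite[Theorem 3]{CR} provides an $H$-invariant character $\chi_H$ such that $\Pi\otimes\chi_H$ descends to $E^H$. It is unique up to characters coming from $E^H$. Its transgression $o_H\in H^2(H,\CC^\times)$ is therefore well defined, and is compatible with restriction and conjugation.

By the theorem on stable elements, there is a class $o\in H^2(\mathcal G,\CC^\times)$ restricting to $o_P$ on every Sylow subgroup $P$. By Tate's theorem that $H^2(G_F,\CC^\times)=0$, the class $o$ is the transgression of an invariant character $\chi$ of finite order. We take $\chi=1$ if $o=0$. Replacing $\Pi$ by $\Pi\otimes\chi$, we may assume that $\Pi$ has a descent $\pi^P$ to each $E^P$.

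Choose integers $n_P$ with $\sum_Pn_P[\mathcal G:P]=1$, and put $Y=\sum_Pn_P\Ind_{E^P}^F\pi^P$. Then $Y_E=\Pi$, and each constituent of each $Y_H$ has base change a multiple of $\Pi$.

Suppose that $\Pi$ descends to $\pi'$ over $E^H$. By (2), $Y_H=\pi'\otimes\rho$ for a unique virtual representation $\rho$ of $H$, and $\rho$ has dimension $1$. Twisting $\pi'$ by a character $\psi$ multiplies $\det\rho$ by $\psi^{-1}$. So there is a unique descent $\pi(H)$ for which $\det\rho=1$. By uniqueness, the $\pi(H)$ are compatible with restriction and conjugation.

The descent $\pi(H)$ exists for every solvable $H$, by induction on $|H|$. Indeed, if $H'$ is normal of prime index in $H$, then $\pi(H')$ is $H$-invariant, and so it descends by \cite{AC}.

Finally, write $1=\sum_jn_j\Ind_{H_j}^{\mathcal G}\psi_j$, with the $H_j$ solvable and the $\psi_j$ characters. Put
$$
\pi=\sum_jn_j\Ind_{E^{H_j}}^F\big(\pi(H_j)\otimes\psi_j\big)\in\cR(F).
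$$
Mackey's formula gives $\pi_H=\pi(H)$ for every solvable $H$. In particular $\pi_E=\Pi$. By adjunction,
$$
\langle\pi,\pi\rangle=\sum_jn_j\langle\pi(H_j)\otimes\psi_j,\pi(H_j)\rangle=\sum_jn_j\langle\psi_j,1\rangle=1 .
$$
Hence $\pi$ is cuspidal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-getz}]
The group $\mathcal G$ is perfect and has trivial Schur multiplier. So Theorem \ref{thm-desc} gives the existence and uniqueness of descents. A descent is $E$-primitive, because a representation induced from a field $K$ with $F\subsetneq K\subseteq E$ has noncuspidal base change.

Conversely, let $\pi$ be $E$-primitive. Let $\Pi$ be a cuspidal constituent of $\pi_E$, and let $K$ be the fixed field of its stabilizer. Then $\pi$ occurs in $\Ind_K^F\pi_1$ for some cuspidal constituent $\pi_1$ of $\Ind_E^K\Pi$. The base change $(\pi_1)_E$ is a multiple of $\Pi$, so Mackey's formula shows that $\Ind_K^F\pi_1$ has norm $1$. It therefore equals $\pi$, and primitivity forces $K=F$.

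By Theorem \ref{thm-desc}, $\pi=\pi_0\otimes\rho$, where $\pi_0$ is the descent of $\Pi$ and $\rho$ is irreducible. The degree of $\rho$ divides $n$, so $\rho$ is trivial and $\pi_E=\Pi$.
\end{proof}

\section{Some group theory}\label{sec-groups}

It remains to prove the statement on finite linear groups used in Lemma \ref{lem-adequate}. Let $k=\overline\FF_\ell$. Recall that a finite subgroup $\Gamma\le\GL_m(k)$ is \textbf{adequate} if its semisimple elements span $M_m(k)$ and
$$
H^1(\Gamma,k)=H^1(\Gamma,M_m(k)/k)=0;
$$
see \cite[Definition 2.20]{Tho17}.

\begin{thm}[Larsen and Pink {\cite[Theorem 0.2]{LP}}]\label{thm-lp}
A finite subgroup $\Gamma\le\GL_m(k)$ has normal subgroups $\Gamma_3\le\Gamma_2\le\Gamma_1$ with the following properties. The index $[\Gamma:\Gamma_1]$ is bounded in terms of $m$. The group $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$. The group $\Gamma_2/\Gamma_3$ is abelian of order prime to $\ell$, and $\Gamma_3$ is an $\ell$-group.
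\end{thm}

If $\Gamma$ is irreducible, then $\Gamma_3=1$. For large $\ell$, it follows that $\Gamma$ has no composition factor of order $\ell$.

\begin{lem}\label{lem-group}
Let $m\ge7$ be prime, let $a_1,\dots,a_m$ satisfy \eqref{eq-indep}, and let $B\ge1$. Let $t\neq\ell$ be a prime that is sufficiently large in terms of these data. Suppose that $\Gamma\le\GL_m(k)$ is finite, irreducible and primitive, and contains an element $z$ of order $t$ with eigenvalues $\zeta_t^{a_j}$. Then every subgroup of $\Gamma$ of index at most $B$ is adequate.
\end{lem}

\begin{proof}
In Theorem \ref{thm-lp} we have $\Gamma_3=1$, and $\Gamma_2$ is scalar by primitivity. The nonscalar element $z$ lies in $\Gamma_1$. Since $m$ is prime and $\Gamma$ is primitive, the derived group $\Gamma'$ of $\Gamma_1$ is irreducible and has a single quasi-simple factor. Its simple quotient has order divisible by $t$, so exceptional Schur multipliers do not occur.

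By Steinberg's theorems and the primality of $m$, the representation of $\Gamma'$ is a Frobenius twist of a restricted irreducible representation of a simple algebraic group. There are only finitely many possibilities for the weights of such a representation of dimension $m$, independently of $\ell$.

Suppose that it is not the standard representation of $\SL_m$ or its dual. Then the group has rank at most $m-3$. So the weights satisfy two independent relations whose coefficients are bounded in terms of $m$ and sum to zero. Up to a scalar, $z$ lies in a maximal torus. The $a_j$ therefore satisfy the same two relations modulo $t$, which contradicts \eqref{eq-indep}.

Thus $\Gamma'$ is conjugate to $\SL_m(\FF)$ or $\SU_m(\FF)$, for a finite field $\FF$ that is large when $t$ is. A subgroup of $\Gamma$ of index at most $B$ then contains $\Gamma'$. It does so with index prime to $\ell$, because the normalizer of $\Gamma'$ is $k^\times\GL_m(\FF)$ or $k^\times\mathrm U_m(\FF)$. It therefore suffices to show that $\Gamma'$ is adequate.

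The span of its semisimple elements is stable under conjugation and contains a Cartan subalgebra, so it is all of $M_m(k)$. The group $\Gamma'$ is perfect, so $H^1(\Gamma',k)=0$. By \cite{JP}, the first cohomology of the irreducible adjoint module has dimension $1$ if $\ell=m$, and is zero otherwise. In the first case, $M_m(k)/k$ is the nonsplit extension of $k$ by that module. In the second case it is that module itself. In either case $H^1(\Gamma',M_m(k)/k)=0$.
\end{proof}

\end{document}
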